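\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm,enumitem,algorithm,algorithmic}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\tilde{\mathcal O}}
\newcommand{\Oh}{\mathcal O}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ba}{\bm a}\newcommand{\bb}{\bm b}\newcommand{\bc}{\bm c}
\newcommand{\bu}{\bm u}\newcommand{\bv}{\bm v}\newcommand{\bw}{\bm w}
\newcommand{\bx}{\bm x}\newcommand{\by}{\bm y}\newcommand{\bz}{\bm z}
\newcommand{\brho}{\bm\rho}\newcommand{\bxi}{\bm\xi}\newcommand{\bal}{\bm\alpha}
\newcommand{\bA}{\bm A}\newcommand{\bB}{\bm B}\newcommand{\bD}{\bm D}
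\newcommand{\bE}{\bm E}\newcommand{\bG}{\bm G}\newcommand{\bH}{\bm H}
\newcommand{\bI}{\bm I}\newcommand{\bJ}{\bm J}\newcommand{\bT}{\bm T}
\newcommand{\bU}{\bm U}\newcommand{\bW}{\bm W}\newcommand{\bX}{\bm X}
\newcommand{\bZ}{\bm Z}\newcommand{\bGa}{\bm\Gamma}\newcommand{\bSi}{\bm\Sigma}
\allowdisplaybreaks

\begin{document}
\title{NSRLS: Recursive Least Squares in Input-Sparsity Time for the Forecasting of Big Time Series Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Randomized numerical linear algebra (RandNLA) fits a least squares model to an $n\times d$ data matrix $\bX$ in $\Ot(\nnz(\bX)+n+d^{\omega})$ time, where $\omega$ is the exponent of matrix multiplication. Forecasting calls for a new fit after every observation, and the classical recursive solution takes $\Oh(nd^2)$ time. We show that, up to logarithmic factors, the sequential problem can be solved within the time bound for a single fit. For any data sequence and any fixed $\varepsilon>0$, our algorithm, called \texttt{NSRLS}, runs in $\Ot(\nnz(\bX)+n+d^{\omega})$ total time and, with high probability, does three things. It forecasts with the minimax optimal logarithmic regret, with the leading constant correct to within a factor $1+\varepsilon$. It holds a $(1+\varepsilon)$-approximate ridge solution after every row. It estimates the leverage score of each row on arrival to within a factor $1+\varepsilon$. The best previous bounds known to us are $\Oh(nd^2)$ for the first task and $\Ot(\nnz(\bX)+n+d^{3})$ for the other two. For weighted autoregressive models of order $p$, our running time is $\Ot(n+p^{\omega})$. When the data react to the published forecasts, the regret guarantee holds at an amortized cost of $\Ot(d^{\omega-1})$ per observation.
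\end{abstract}

\section{Introduction}\label{sec:intro}

\emph{Sequential forecasting} is the task of predicting each term of a series from the information available just before it is observed. For linear models, including \emph{autoregressive} (\texttt{AR}) models with or without covariates, the standard method is to refit by least squares whenever an observation arrives. \emph{Recursive least squares} (RLS) \cite{Plackett} does this with $\Oh(d^2)$ operations per observation for $d$ predictors. A small modification due to Vovk \cite{Vovk} and Azoury and Warmuth \cite{AW} gives a guarantee that needs no stochastic model. On every bounded sequence of length $n$, the total squared forecast error exceeds that of the best regularized fit in hindsight by only $\Oh(d\log n)$. This excess is called the \emph{regret}.

For a single fit, randomized numerical linear algebra (RandNLA) has removed the cost of $d^2$ per row: apart from a term independent of $n$, the work is nearly proportional to the size of the input \cite{CW,NN,CLM}. Eshragh, Roosta, Nazari and Mahoney \cite{LSAR} used leverage score sampling to fit \texttt{AR} models to big time series. They motivated their \texttt{LSAR} algorithm in part by applications in which forecasts must be produced before the next data arrive. \texttt{LSAR} itself works on a completed data set. This raises the question of whether the speed of RandNLA is available in the sequential problem.

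There are two obstacles. The first is accuracy. Sampling and sketching naturally give a loss within a factor $1+\varepsilon$ of the optimum. Since the optimum grows linearly with $n$, such a guarantee allows a regret of order $\varepsilon n$. The second is latency. Fast offline algorithms handle many rows at once by fast matrix multiplication, whereas a forecaster must respond to each row before seeing the next. We overcome both, and obtain the following results.

\begin{enumerate}[label=(\roman*)]
\item We prove that restricting a ridge problem to a random subspace, with a slightly inflated prior, does not increase its optimal value and nearly preserves its leverage scores.
\item By nesting such subspaces, we construct \texttt{NSRLS} (nested subspace RLS), which produces leverage scores, coefficient vectors and forecasts online within the offline time bound.
\item We show that its regret is minimax optimal, including the leading constant up to a factor $1+\varepsilon$.
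\item We extend the algorithm to exploit the lag structure of \texttt{AR} models, and to handle data that depend on earlier forecasts.
\end{enumerate}

Section~\ref{sec:background} reviews the sequential problem and earlier work. Section~\ref{sec:theory} gives the algorithm and its guarantees, and Section~\ref{sec:conclusion} discusses what remains open. The proofs are collected in Appendix~\ref{sec:proofs}.

\subsubsection*{Notation}

Bold symbols are column vectors or matrices. We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, $\|\bv\|_{\bH}^2=\bv^\top\bH\bv$, and $\preceq$ for the semidefinite order. The number of nonzero entries of $\bX$ is $\nnz(\bX)$. Time is measured in exact operations on real numbers, including square roots and Gaussian and Bernoulli draws. We fix $\omega\in(2,3]$ such that $m\times m$ matrices can be multiplied in $\Oh(m^\omega)$ time. Block recursion then gives the same bound for Cholesky factorization and triangular inversion. One may take $\omega=2.372$ \cite{ADV}, or any $\omega>9/4$ according to the recent preprint \cite{OAI}. The symbol $\Ot$ hides a fixed power of $\log(2nd\kappa/(\varepsilon\delta))$, where $\delta$ is the failure probability and $\kappa$ is defined in \eqref{eq:kappa}.

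\section{Background}\label{sec:background}

We first recall the quantities computed by RLS (Section~\ref{sec:rls}), and then what is known about approximating them (Section~\ref{sec:rand}).

\subsection{Recursive Least Squares and Forecasting}\label{sec:rls}

In round $t=1,\dots,n$, a predictor $\bx_t\in\R^d$ is revealed, a forecast is made, and the response $y_t\in\R$ is revealed. For an $\mathtt{AR}(p)$ model, $\bx_t$ consists of the previous $p$ responses. Let $\bX$ have rows $\bx_t^\top$ and let $\by$ have entries $y_t$. Except in Theorem~\ref{thm:adaptive}, the data form an arbitrary sequence that does not depend on the random choices of the algorithm. Such a sequence is called \emph{oblivious}.

For a regularization parameter $\lambda>0$, put
\[
\mathcal L_t(\bw)=\lambda\|\bw\|^2+\sum_{i\le t}(y_i-\bx_i^\top\bw)^2,\qquad
\bA_t=\lambda\bI+\sum_{i\le t}\bx_i\bx_i^\top .
\]
Let $\OPT_t$ and $\bw_t^\star$ be the minimum and the minimizer of $\mathcal L_t$. The \emph{score} $h_t$ and the \emph{online leverage score} $\ell_t$ of row $t$ are
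\[
h_t=\bx_t^\top\bA_{t-1}^{-1}\bx_t,\qquad \ell_t=\bx_t^\top\bA_t^{-1}\bx_t=\frac{h_t}{1+h_t}.
\]
We have $\mathcal L_t(\bw)=\OPT_{t-1}+\|\bw-\bw_{t-1}^\star\|_{\bA_{t-1}}^2+(y_t-\bx_t^\top\bw)^2$. Minimizing this expression, and applying the matrix determinant lemma, gives the classical identities (see, e.g., \cite{ZK})
\begin{equation}\label{eq:rls}
\sum_{i\le t}\frac{(y_i-\bx_i^\top\bw_{i-1}^\star)^2}{1+h_i}=\OPT_t,
\qquad
\prod_{i\le t}(1+h_i)=\det(\bA_t/\lambda).
\end{equation}
Since $\ell_i\le\log(1+h_i)$, it follows that
\begin{equation}\label{eq:sumlev}
\sum_{i\le t}\ell_i\le\log\det(\bA_t/\lambda)\le d\log(1+\|\bX\|^2/\lambda).
\end{equation}
Our running times depend polylogarithmically on the dynamic range
\begin{equation}\label{eq:kappa}
\kappa=\bigl(1+\|\bX\|^2/\lambda\bigr)\,\|\by\|^2/y_{t_0}^2,
\end{equation}
where $y_{t_0}$ is the first nonzero response. If $\by=\bm 0$, the ratio is read as $1$. The algorithm does not need to know $\kappa$.

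\paragraph{Regret.} If $|y_t|\le Y$, the Vovk--Azoury--Warmuth forecasts $\bx_t^\top\bw_{t-1}^\star/(1+h_t)$ have total squared error at most
\begin{equation}\label{eq:vaw}
\OPT_n+Y^2\log\det(\bA_n/\lambda).
\end{equation}
For $\lambda=1$ and predictors in $[-1,1]^d$, the regret is thus at most $dY^2\log(1+n)$. The coefficient $dY^2$ is optimal as $n\to\infty$, even for randomized forecasters and oblivious data \cite{Vovk}.

The Online Newton Step \cite{HAK} gives logarithmic regret for more general losses. It also spends order $d^2$ per round, as does its recent faster variant \cite{WZZ}. Low-rank sketches reduce this cost \cite{Luo}, but their regret bounds depend on the part of the spectrum that the sketch discards. Fast transversal filters \cite{CK} run RLS in $\Oh(d)$ time per round, but they need consecutive rows to be shifts of one another.

\subsection{Online Leverage Scores and RandNLA}\label{sec:rand}

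When all rows are available, least squares and leverage score estimation to a fixed relative accuracy take $\Ot(\nnz(\bX)+n+d^\omega)$ time \cite{NN,CLM}. Cohen, Musco and Pachocki \cite{CMP} showed that keeping rows with probabilities proportional to $\ell_t$ gives a spectral approximation with $\Ot(d)$ rows. They also noted that time can be saved by processing rows in batches, which delays the answers. Goranci et al.\ \cite{GKP} recently proved that online sampling remains valid for adaptively chosen rows, and gave a nearly linear time implementation for graph Laplacians.

The closest work for general matrices is that of Jiang, Peng and Weinstein \cite{JPW}. They maintain a $(1+\varepsilon)$-approximate solution under row insertions by estimating the scores with a random projection and updating an inverse for each sampled row. For fixed $\varepsilon$, the term added to the cost of reading the data is $\Ot(d^3)$ for oblivious rows, and $\Ot(d^5)$ in their analysis of adaptive rows. They also prove that, under the online matrix--vector conjecture, inverse polynomial accuracy requires $d^{2-o(1)}$ time per row. They do not address regret. Their lower bound indicates that it cannot be controlled cheaply by tracking $\bw_t^\star$ to high accuracy.

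Our construction draws on several existing ideas. Replacing a covariance matrix by a few Gaussian samples, and inflating it to compensate, is standard practice in ensemble Kalman filtering \cite{Evensen,AA}. LeJeune et al.\ \cite{LeJeune} showed that sketching acts asymptotically as additional ridge regularization, and sketch sizes governed by the effective dimension appear in \cite{ACW}. Storjohann and Yang \cite{SY} used a relaxed representation of the inverse to bring fast matrix multiplication to the online solution of leading principal subsystems. We use sketch-based preconditioning \cite{RT} as a subroutine. Finally, as in \texttt{LSAR} \cite{LSAR}, the scores estimated at one stage provide the sampling probabilities for the next.

\subsection{Theoretical Contributions}

The following claim summarizes Theorems~\ref{thm:accuracy}--\ref{thm:adaptive} and their corollaries.

\paragraph{Claim (Informal).} For every fixed $\varepsilon>0$, the following hold with high probability.
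\begin{itemize}
\item Theorem~\ref{thm:time} and Corollary~\ref{cor:regret}: The regret bound in \eqref{eq:vaw} is attained, up to a factor $1+\varepsilon$ and an additive $\varepsilon Y^2$, in $\Ot(\nnz(\bX)+n+d^\omega)$ total time. The methods of \cite{Vovk,AW} take $\Oh(nd^2)$.
\item Theorems~\ref{thm:accuracy} and \ref{thm:time}: In the same time, every online leverage score and every intermediate least squares problem is approximated within a factor $1+\varepsilon$, with no delay. This lowers the additive term of \cite{JPW} for oblivious data from $d^3$ to the offline value $d^\omega$.
\item Corollary~\ref{cor:ar}: For an $\mathtt{AR}(p)$ model with arbitrary observation weights, the total time is $\Ot(n+p^\omega)$.
\item Theorem~\ref{thm:adaptive}: If the data react to the published forecasts, then $\Ot(d^{\omega-1})$ amortized time per round suffices for $n\ge d$.
\end{itemize}

\begin{remark}
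The last intermediate problem is the offline problem. Hence a smaller exponent than $\omega$ in our bound would give the same improvement offline. The gain for forecasting does not depend on fast matrix multiplication: with $\omega=3$, the cost still falls from $nd^2$ to $\Ot(\nnz(\bX)+n+d^3)$.
\end{remark}

\section{Theoretical Results}\label{sec:theory}

A stretch of rows whose leverage scores sum to $b$ carries information about roughly $b$ directions, however long the stretch is. These directions are not known in advance. We show that a random subspace of dimension slightly larger than $b$ can be used in their place. The same reduction can then be applied inside that subspace to shorter stretches, and repeated until the dimension is polylogarithmic.

\subsection{Leverage Scores and Residuals in Random Subspaces}

\begin{definition}[Local Model]\label{def:model}
A \emph{local model} of dimension $m$ consists of a starting time $s$, a center $\bc\in\R^d$ and a matrix $\bZ\in\R^{d\times m}$. It represents the coefficient vectors $\bc+\bZ\ba$ with $\ba\in\R^m$. For $s<i\le n$, put $\bz_i=\bZ^\top\bx_i$ and $r_i=y_i-\bx_i^\top\bc$. For $s\le t\le n$, put
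\[
F_t(\ba)=\|\ba\|^2+\sum_{s<i\le t}(r_i-\bz_i^\top\ba)^2,\qquad
\bH_t=\bI+\sum_{s<i\le t}\bz_i\bz_i^\top .
\]
The \emph{value} $V_t$ is the minimum of $F_t$, attained at $\ba_t$. For $t>s$, the \emph{local score} is $g_t=\bz_t^\top\bH_{t-1}^{-1}\bz_t$. The \emph{root} is the model $(0,\bm 0,\lambda^{-1/2}\bI)$, for which $V_t=\OPT_t$ and $g_t=h_t$.
\end{definition}

Every local model is a ridge problem with regularization $1$, so \eqref{eq:rls} applies to it. To compare two models, define, for a matrix $\bU$ with $m$ columns and possibly no rows,
\begin{align*}
\mathcal V(\bU,\brho)&=\min_{\ba}\bigl\{\|\ba\|^2+\|\brho-\bU\ba\|^2\bigr\}=\brho^\top(\bI+\bU\bU^\top)^{-1}\brho,\\
\mathcal G(\bU,\bu)&=\bu^\top(\bI+\bU^\top\bU)^{-1}\bu .
\end{align*}
A linear change of features moves these two quantities by the same quadratic form, with opposite signs.

\begin{theorem}[Exact Effect of a Change of Features]\label{thm:exact}
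Let $\bGa\in\R^{m\times m'}$ and $\bD=\bGa\bGa^\top-\bI$, and define
\begin{equation}\label{eq:psi}
\Psi(\bv)=\bv^\top\bD\bv-(\bU\bD\bv)^\top(\bI+\bU\bGa\bGa^\top\bU^\top)^{-1}(\bU\bD\bv).
\end{equation}
Put $\bv_1=\bU^\top(\bI+\bU\bU^\top)^{-1}\brho$ and $\bv_2=(\bI+\bU^\top\bU)^{-1}\bu$. Then
\[
\mathcal V(\bU\bGa,\brho)=\mathcal V(\bU,\brho)-\Psi(\bv_1),\qquad
\mathcal G(\bU\bGa,\bGa^\top\bu)=\mathcal G(\bU,\bu)+\Psi(\bv_2).
\]
Moreover, $\|\bv_1\|^2\le\mathcal V(\bU,\brho)$ and $\|\bv_2\|^2\le\mathcal G(\bU,\bu)$.
\end{theorem}

The vectors $\bv_1$ and $\bv_2$ do not depend on $\bGa$. Suppose that $\bGa$ is a large enough Gaussian sketch, scaled so that the mean of $\bD$ is positive and of order $\eta$. Then, on a fixed unit vector, the first term of \eqref{eq:psi} is positive and of order $\eta$, while the second is $\Oh(\eta^2)$. The value therefore does not increase, and the price is a slight increase of the scores. This is what allows logarithmic regret, because the scores sum to $\Ot(d)$ whereas the value may be of order $n$.

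From now on, $0<\eta\le1/100$, $0<\zeta\le1$ and $\tau\ge1$ are parameters, and $C_0\ge1$ is the absolute constant of Lemma~\ref{lem:tools}.

\begin{definition}[Summary and Child]\label{def:child}
A \emph{summary} of a local model at time $\sigma\ge s$ consists of a vector $\tilde\ba$ and a positive definite matrix $\tilde\bH$. It is \emph{accurate} if
\begin{equation}\label{eq:accurate}
(1-\eta)\bH_\sigma\preceq\tilde\bH\preceq(1+\eta)\bH_\sigma,\qquad
\|\tilde\ba-\ba_\sigma\|_{\bH_\sigma}^2\le\zeta^2V_\sigma .
\end{equation}
Given a summary, compute a square matrix $\bB$ with $\bB\bB^\top=\tilde\bH^{-1}$, and draw $\bG\in\R^{m\times m'}$ with independent $N(0,1/m')$ entries. The resulting \emph{child} is the local model
\[
\bigl(\sigma,\ \bc+\bZ\tilde\ba,\ \sqrt{1+5\eta}\,\bZ\bB\bG\bigr).
\]
Its values and scores are written $V'_t$ and $g'_t$.
\end{definition}

\begin{theorem}[Relative Errors for a Child]\label{thm:child}
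Fix the data, a local model, an accurate summary at time $\sigma$, a time $t>\sigma$ and a number $b\ge0$. Suppose that
\begin{equation}\label{eq:budget}
\sum_{\sigma<i<t}\frac{g_i}{1+g_i}\le b
\end{equation}
and $m'\ge C_0(2b+4+\tau)/\eta^2$. Then, with probability at least $1-2e^{-\tau}$,
\begin{subequations}\label{eq:child}
\begin{gather}
g_t\le g'_t\le(1+8\eta)g_t,\label{eq:childscore}\\
(1-8\eta)(V_t-V_\sigma)-2\zeta V_t\le V'_t\le V_t-V_\sigma+2\zeta V_t.\label{eq:childvalue}
\end{gather}
\end{subequations}
\end{theorem}

The upper bound in \eqref{eq:childvalue} has no error of order $\eta$. Its only error comes from $\zeta$, which enters the running time of the following procedure logarithmically.

\begin{definition}[Summary by Leverage Score Sampling]\label{def:sample}
Given numbers $\hat\ell_i\ge0$, put $\nu=3(\tau+\log 2d)/\eta^2$. Include each $i\in(s,\sigma]$ in a set $S$ independently with probability $\pi_i=\min\{1,\nu\hat\ell_i\}$, and set
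\[
\tilde\bH=\bI+\sum_{i\in S}\pi_i^{-1}\bz_i\bz_i^\top .
\]
Starting from $\ba=\tilde\bH^{-1}\sum_{i\in S}\pi_i^{-1}r_i\bz_i$, perform $\lceil\tau+\log(1/\zeta)\rceil$ iterations of
\begin{equation}\label{eq:iterate}
\ba\leftarrow\ba-\tilde\bH^{-1}\Bigl(\ba+\bZ^\top\sum_{s<i\le\sigma}\bx_i\bigl(\bx_i^\top(\bc+\bZ\ba)-y_i\bigr)\Bigr),
\end{equation}
and call the result $\tilde\ba$.
\end{definition}

Only the sampled features $\bz_i$ are formed. The remaining rows enter through \eqref{eq:iterate}, at a cost proportional to their number of nonzero entries.

\subsection{\texttt{NSRLS} Algorithm for Sequential Fitting and Forecasting}

Given $0<\varepsilon,\delta<1$, set
\begin{equation}\label{eq:params}
L=\lceil\log_2 2d\rceil,\quad R=64L^2,\quad \eta=\frac{\varepsilon}{100L},\quad
\zeta=\frac{\eta}{2n^2},\quad \tau=\log\frac{12Ln^2}{\delta},\quad C_1=8C_0 .
\end{equation}
Let $k$ be the largest positive integer with $\eta^2d/(C_1R^k)\ge\tau$, so that $k\le L$. If there is no such integer, then $d=\Ot(\varepsilon^{-2})$ and we run exact RLS, which satisfies all the bounds below. Otherwise, define dimensions and budgets by
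\begin{equation}\label{eq:levels}
m_j=\lceil d/R^j\rceil\quad(0\le j\le k),\qquad
b_j=\frac{\eta^2d}{C_1R^j}\quad(1\le j<k),\qquad b_k=\frac12 .
\end{equation}
Algorithm~\ref{alg:main} keeps one local model at each level $0,\dots,k$. Level $0$ holds the root, and level $j\ge1$ holds a child of dimension $m_j$ of the model at level $j-1$. Only the model at level $k$, called the \emph{leaf}, is updated in every round.

\begin{algorithm}[ht]
\caption{\texttt{NSRLS}: Nested Subspace Recursive Least Squares}\label{alg:main}
\begin{algorithmic}
\STATE \textbf{Input:} $n$, $d$, $\lambda$, $\varepsilon$, $\delta$, and a stream $(\bx_t,y_t)$.
\STATE \emph{Step 0.} Place the root at level $0$. For $j=1,\dots,k$, place at level $j$ a child of level $j-1$ started at time $0$, with \emph{load} zero. Set $Q_0=0$.
\FOR{$t=1,\dots,n$}
\STATE \emph{Step 1.} Read $\bx_t$. Using the leaf, output $\hat y_t=\bx_t^\top\bc+\bz_t^\top\ba_{t-1}$ and $\hat h_t=g_t$.
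\STATE \emph{Step 2.} Read $y_t$, store the row, and update $\ba_t$ and $\bH_t^{-1}$ of the leaf by RLS.
\STATE \emph{Step 3.} With the convention $0/0=0$, compute
\[
\hat\ell_t=\frac{\hat h_t}{1+\hat h_t},\quad q_t=\frac{(y_t-\hat y_t)^2}{1+\hat h_t},\quad Q_t=Q_{t-1}+q_t,\quad \mu_t=\hat\ell_t+d\,\frac{q_t}{Q_t},
\]
and add $\mu_t$ to the loads of levels $1,\dots,k$.
\STATE \emph{Step 4.} If some level $j$ has load greater than $b_j$, take the smallest such $j$. For $i=j,\dots,k$ in turn, \emph{refresh} level $i$: summarize level $i-1$ at time $t$ by Definition~\ref{def:sample}, and place the resulting child at level $i$ with load zero.
\STATE \emph{Step 5.} Let $\hat\bw_t$ be the center of the current leaf.
\ENDFOR
\end{algorithmic}
\end{algorithm}

Every summary and every child uses fresh randomness. The vector $\hat\bw_t$ is stored explicitly and is rewritten only when the leaf is replaced.

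\begin{theorem}[\texttt{NSRLS} Accuracy]\label{thm:accuracy}
For every oblivious data sequence, with probability at least $1-\delta$, the following hold simultaneously for all $t\le n$:
\begin{subequations}
\begin{gather}
h_t\le\hat h_t\le(1+\varepsilon)h_t,\label{eq:A}\\
\sum_{i\le t}\frac{(y_i-\hat y_i)^2}{1+\hat h_i}\le\Bigl(1+\frac{\varepsilon}{n}\Bigr)\OPT_t,\label{eq:B}\\
\mathcal L_t(\hat\bw_t)\le(1+\varepsilon)\OPT_t.\label{eq:C}
\end{gather}
\end{subequations}
In particular, $\ell_t\le\hat\ell_t\le(1+\varepsilon)\ell_t$.
\end{theorem}

Inequality \eqref{eq:B} is the counterpart of the first identity in \eqref{eq:rls}. It compares cumulative errors, and does not assert that each forecast is close to the RLS forecast.

\begin{theorem}[\texttt{NSRLS} Computational Complexity]\label{thm:time}
With probability at least $1-\delta$, the conclusions of Theorem~\ref{thm:accuracy} hold and the total running time is
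\[
\Ot\left(\frac{\nnz(\bX)}{\varepsilon^2}+\frac{n+d^\omega}{\varepsilon^4}\right).
\]
\end{theorem}

\begin{corollary}[\texttt{NSRLS} Regret]\label{cor:regret}
Let $\tilde y_t=\hat y_t/(1+\hat h_t)$ and suppose that $|y_t|\le Y$ for all $t$. Whenever \eqref{eq:A} and \eqref{eq:B} hold for all $t$, we have, for every $t\le n$,
\[
\sum_{i\le t}(y_i-\tilde y_i)^2\le\OPT_t+(1+\varepsilon)Y^2\log\det(\bA_t/\lambda)+\varepsilon Y^2 .
\]
\end{corollary}

\subsection{Autoregressive Models and Adaptive Data}

The data matrix of an $\mathtt{AR}(p)$ model has about $np$ nonzero entries but is described by $n$ numbers. Consider a series $\chi_1,\chi_2,\dots$, with $\chi_t=0$ for $t\le0$, and the weighted model with covariates
\begin{equation}\label{eq:arx}
\bx_t=\gamma_t\,[\chi_{t-1},\dots,\chi_{t-p},\bm f_t^\top]^\top,\qquad y_t=\gamma_t\chi_t .
\end{equation}
The weight $\gamma_t\in\R$ and the covariates $\bm f_t\in\R^{d-p}$ are revealed at the start of round $t$, and $\chi_t$ is revealed at its end. The weights may correct for changing volatility, or may vanish on windows with missing values. Arbitrary weights and covariates destroy the shift structure used by fast transversal filters.

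\begin{corollary}[Weighted \texttt{AR} Models]\label{cor:ar}
For the data \eqref{eq:arx}, Theorem~\ref{thm:time} holds with total running time
\[
\Ot\Bigl(\varepsilon^{-4}\Bigl(n+\sum_{t\le n}\nnz(\bm f_t)+d^\omega\Bigr)\Bigr).
\]
\end{corollary}

In control or trading, the forecasts may influence later data. Suppose that after Step~1 of each round, a message of $\beta$ bits computed from the algorithm's outputs is published, where $1\le\beta=\Oh(\log 2n)$. We call the data \emph{adaptive} if each $\bx_t$ and $y_t$ may depend arbitrarily on the messages published before it is revealed, but not otherwise on the random choices of the algorithm.

\begin{theorem}[Adaptive Data]\label{thm:adaptive}
Modify Algorithm~\ref{alg:main} by adding $\beta$ to $\tau$ and to every $\mu_t$, and by using the exact summaries $(\ba_\sigma,\bH_\sigma)$. For adaptive data, with probability at least $1-\delta$, the conclusions of Theorem~\ref{thm:accuracy} hold and the total running time is $\Ot\bigl((n+d)d^{\omega-1}/\varepsilon^4\bigr)$.
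\end{theorem}

For example, one can publish $\tilde y_t$ clipped to $[-Y,Y]$ and rounded to the nearest multiple of $Y/n$. Clipping does not increase the error, and rounding adds at most $2Y^2/n$ per round. The published forecasts then satisfy the bound of Corollary~\ref{cor:regret} with an extra $2Y^2$, against an opponent who sees all of them.

\section{Conclusion}\label{sec:conclusion}

We have shown that online leverage scores, all intermediate least squares fits, and forecasts with minimax regret can be obtained within the time bound that RandNLA gives for one offline fit, up to logarithmic factors. The main tool is a one-sided guarantee for inflated random subspaces, which can be composed across scales without an error proportional to $\varepsilon$ times the total loss.

The results are theoretical, and we report no experiments. The time bounds are amortized and assume exact arithmetic, and the constants and logarithmic factors are large. Unlike RLS, the algorithm stores its input. Two questions remain open: whether the same guarantees are possible with $\Ot(d^2)$ memory, and whether the bound of Theorem~\ref{thm:time} can be attained for adaptive data.

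\appendix
\section{Technical Lemmas and Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:exact}}

\begin{proof}
Put $\bJ=\bI+\bU\bU^\top$ and $\bJ'=\bJ+\bU\bD\bU^\top=\bI+\bU\bGa\bGa^\top\bU^\top$. Both are positive definite. We have
\[
\mathcal V(\bU\bGa,\brho)=\max_{\bb}\bigl\{2\bb^\top\brho-\bb^\top\bJ'\bb\bigr\}.
\]
With $\bb=\bJ^{-1}\brho+\bxi$, the expression in braces becomes
\[
\mathcal V(\bU,\brho)-\bv_1^\top\bD\bv_1-2\bxi^\top\bU\bD\bv_1-\bxi^\top\bJ'\bxi .
\]
Maximizing over $\bxi$ gives the first identity. Next, $\mathcal G(\bU,\bu)=\mathcal V(\bU^\top,\bu)$ for every $\bU$ and $\bu$, so
\[
\mathcal G(\bU\bGa,\bGa^\top\bu)=\min_{\bb}\bigl\{\|\bb\|^2+(\bu-\bU^\top\bb)^\top(\bI+\bD)(\bu-\bU^\top\bb)\bigr\}.
\]
Substitute $\bb=\bU\bv_2+\bxi$. Since $\bu-\bU^\top\bU\bv_2=\bv_2$ and $\mathcal G(\bU,\bu)=\|\bv_2\|^2+\|\bU\bv_2\|^2$, the expression in braces becomes
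\[
\mathcal G(\bU,\bu)+\bv_2^\top\bD\bv_2-2\bxi^\top\bU\bD\bv_2+\bxi^\top\bJ'\bxi .
\]
Minimizing over $\bxi$ gives the second identity. The norm bounds follow from the formula for $\mathcal G(\bU,\bu)$ just used and from $\mathcal V(\bU,\brho)=\|\bv_1\|^2+\|\bJ^{-1}\brho\|^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:child}}

We use three known concentration bounds.

\begin{lemma}[\cite{KL,DS,Tropp}]\label{lem:tools}
Let $0<\eta<1$ and $\tau\ge1$.
\begin{enumerate}[label=(\alph*)]
\item There is an absolute constant $C_0\ge1$ with the following property. Suppose that $\|\bSi\|\le3$ and $m'\ge C_0(\tr\bSi+\tau)/\eta^2$. Then the average $\hat\bSi$ of the outer products of $m'$ independent $N(\bm0,\bSi)$ vectors satisfies $\|\hat\bSi-\bSi\|\le\eta$ with probability at least $1-e^{-\tau}$.
\item An $m\times m'$ matrix with independent $N(0,1/m')$ entries has norm at most $\sqrt{m/m'}+1+\sqrt{2\tau/m'}$ with probability at least $1-e^{-\tau}$.
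\item If independent positive semidefinite $m\times m$ matrices have norms at most $1/\nu$ and their means sum to $\bI$, then their sum lies between $(1-\eta)\bI$ and $(1+\eta)\bI$ with probability at least $1-2me^{-\eta^2\nu/3}$.
\end{enumerate}
\end{lemma}

Part (a) follows from the bound of \cite{KL}, which states that $\|\hat\bSi-\bSi\|\le C\|\bSi\|\max\{\sqrt x,x\}$ with the given probability, where $x=(\tr\bSi/\|\bSi\|+\tau)/m'$.

\begin{lemma}\label{lem:psi}
Fix $\bU$, $\bv$ and a square matrix $\bT$ such that
\[
\tr\bigl(\bU^\top(\bI+\bU\bU^\top)^{-1}\bU\bigr)\le b+1,\qquad (1+3\eta)\bI\preceq\bT\bT^\top\preceq(1+7\eta)\bI .
\]
Let $\bGa=\bT\bG$, with $\bG$ as in Definition~\ref{def:child} and $m'\ge C_0(2b+4+\tau)/\eta^2$. Then $0\le\Psi(\bv)\le8\eta\|\bv\|^2$ with probability at least $1-e^{-\tau}$.
\end{lemma}

\begin{proof}
We may assume $\|\bv\|=1$. Let $\bJ$ and $\bJ'$ be as in the previous proof. Put $\bW_0=\bJ^{-1/2}\bU$, and let $\bW$ be $\bW_0$ with the row $\bv^\top$ appended. Then $\|\bW_0\|\le1$, $\|\bW\|^2\le2$ and $\|\bW\|_F^2\le b+2$. Write $\bD=\bD_0+\bE$, where
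\[
\bD_0=\bT\bT^\top-\bI,\qquad \bE=\bT(\bG\bG^\top-\bI)\bT^\top .
\]
The matrix $\bSi=\bW\bT\bT^\top\bW^\top$ has norm at most $3$ and trace at most $2b+4$. By Lemma~\ref{lem:tools}(a), $\|\bW\bE\bW^\top\|\le\eta$ with the stated probability. Taking blocks gives
\[
|\bv^\top\bE\bv|\le\eta,\qquad\|\bW_0\bE\bv\|\le\eta,\qquad\|\bW_0\bE\bW_0^\top\|\le\eta .
\]
Since $3\eta\bI\preceq\bD_0\preceq7\eta\bI$, we obtain $2\eta\le\bv^\top\bD\bv\le8\eta$, $\|\bW_0\bD\bv\|\le8\eta$, and
\[
\bJ'=\bJ^{1/2}(\bI+\bW_0\bD\bW_0^\top)\bJ^{1/2}\succeq(1-\eta)\bJ .
\]
The term subtracted in \eqref{eq:psi} is therefore between $0$ and $64\eta^2/(1-\eta)$. The latter is at most $\eta$, because $\eta\le1/100$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:child}]
Write $\bH=\bH_\sigma$, $\bu_i=\bH^{-1/2}\bz_i$ and $\bT=\sqrt{1+5\eta}\,\bH^{1/2}\bB$. By \eqref{eq:accurate}, the eigenvalues of $\bT\bT^\top$ lie between $(1+5\eta)/(1+\eta)\ge1+3\eta$ and $(1+5\eta)/(1-\eta)\le1+7\eta$. The features of the child are $\bGa^\top\bu_i$, where $\bGa=\bT\bG$.

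For $l\in\{t-1,t\}$, let $\bU_l$ have rows $\bu_i^\top$ for $\sigma<i\le l$. Then $\bI+\bU_l^\top\bU_l=\bH^{-1/2}\bH_l\bH^{-1/2}$, and \eqref{eq:budget} gives
\[
\tr\bigl(\bU_l^\top(\bI+\bU_l\bU_l^\top)^{-1}\bU_l\bigr)=\sum_{\sigma<i\le l}\bz_i^\top\bH_l^{-1}\bz_i
\le\sum_{\sigma<i\le l}\bz_i^\top\bH_i^{-1}\bz_i=\sum_{\sigma<i\le l}\frac{g_i}{1+g_i}\le b+1 .
\]
We have $g_t=\mathcal G(\bU_{t-1},\bu_t)$ and $g'_t=\mathcal G(\bU_{t-1}\bGa,\bGa^\top\bu_t)$. Theorem~\ref{thm:exact} and Lemma~\ref{lem:psi} thus give \eqref{eq:childscore}, except with probability $e^{-\tau}$.

For the values, let $\brho$ and $\tilde\brho$ have entries $r_i-\bz_i^\top\ba_\sigma$ and $r_i-\bz_i^\top\tilde\ba$, respectively, for $\sigma<i\le t$. Since $F_\sigma(\ba)=V_\sigma+\|\ba-\ba_\sigma\|_{\bH}^2$,
\[
V_t-V_\sigma=\mathcal V(\bU_t,\brho),\qquad V'_t=\mathcal V(\bU_t\bGa,\tilde\brho).
\]
Put $\tilde V=\mathcal V(\bU_t,\tilde\brho)$. By Theorem~\ref{thm:exact} and Lemma~\ref{lem:psi}, $(1-8\eta)\tilde V\le V'_t\le\tilde V$, except with probability $e^{-\tau}$.

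It remains to compare $\tilde V$ with $V_t-V_\sigma$. The function $\mathcal V(\bU_t,\cdot)^{1/2}$ is a norm, $\mathcal V(\bU_t,\bU_t\ba)\le\|\ba\|^2$ for all $\ba$, and $\brho-\tilde\brho=\bU_t\bH^{1/2}(\tilde\ba-\ba_\sigma)$. Hence $|\tilde V^{1/2}-(V_t-V_\sigma)^{1/2}|\le\zeta V_\sigma^{1/2}$ by \eqref{eq:accurate}, and so
\[
|\tilde V-(V_t-V_\sigma)|\le2\zeta\sqrt{V_\sigma(V_t-V_\sigma)}+\zeta^2V_\sigma\le2\zeta V_t .
\]
This proves \eqref{eq:childvalue}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:accuracy}}

\begin{lemma}\label{lem:sample}
Fix a local model of dimension at most $d$, and numbers $\hat\ell_i\ge g_i/(1+g_i)$ for $s<i\le\sigma$. With probability at least $1-3e^{-\tau}$, the summary of Definition~\ref{def:sample} is accurate and $|S|\le2\nu\sum_{s<i\le\sigma}\hat\ell_i+\tau$.
\end{lemma}

\begin{proof}
Write $\bH=\bH_\sigma$. Then $\bz_i^\top\bH^{-1}\bz_i\le\bz_i^\top\bH_i^{-1}\bz_i\le\hat\ell_i$. In particular, $\pi_i=0$ only if $\bz_i=\bm0$. Thus $\bH^{-1/2}\tilde\bH\bH^{-1/2}$ has mean $\bI$, and each of its summands with $0<\pi_i<1$ has norm at most $1/\nu$. The deterministic summands can be divided into pieces of that size. Lemma~\ref{lem:tools}(c) gives the first part of \eqref{eq:accurate}, except with probability $e^{-\tau}$.

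Let $\tilde F(\ba)=\|\ba\|^2+\sum_{i\in S}\pi_i^{-1}(r_i-\bz_i^\top\ba)^2$. The starting point $\ba^{0}$ of the iteration minimizes $\tilde F$, so
\[
\|\ba^0-\ba_\sigma\|_{\tilde\bH}^2=\tilde F(\ba_\sigma)-\tilde F(\ba^0)\le\tilde F(\ba_\sigma).
\]
The right side has mean at most $V_\sigma$. By Markov's inequality, it is at most $e^\tau V_\sigma$ except with probability $e^{-\tau}$. On these two events, $\|\ba^0-\ba_\sigma\|_{\bH}^2\le2e^\tau V_\sigma$.

The vector in parentheses in \eqref{eq:iterate} equals $\bH(\ba-\ba_\sigma)$. Each iteration therefore multiplies the error in the $\bH$-norm by at most $\|\bI-\bH^{1/2}\tilde\bH^{-1}\bH^{1/2}\|\le\eta/(1-\eta)\le e^{-1}$. The final squared error is at most $2e^{-\tau}\zeta^2V_\sigma\le\zeta^2V_\sigma$.

Finally, $\mathbb E\,e^{|S|}\le\exp(2\sum_i\pi_i)$, and Markov's inequality gives the bound on $|S|$ except with probability $e^{-\tau}$.
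\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:accuracy}]
By \eqref{eq:levels} and the choice of $k$, for $1\le j\le k$,
\begin{equation}\label{eq:sizes}
m_j\ge\frac{8C_0\max\{b_j,\tau\}}{\eta^2}\ge\frac{C_0(3b_j+4+\tau)}{\eta^2},\qquad
m_{j-1}\le Rm_j,\qquad b_j\le\frac{\eta^2d}{R^j}.
\end{equation}
We call a model \emph{active} in round $t$ if it occupies its level during Steps 1--3 of that round.

\medskip\noindent\emph{The good event.} Consider the creation of a child at level $j$ and time $\sigma$. We say that it \emph{fails} in any of the following cases.
\begin{enumerate}[label=(F\arabic*)]
\item The hypothesis of Lemma~\ref{lem:sample} holds for the parent, but its conclusion does not.
\item $\|\bG\|>\sqrt R+2$.
\item The summary is accurate and, for some $t\in(\sigma,n]$, condition \eqref{eq:budget} holds with $b=b_j$ but \eqref{eq:child} does not.
\end{enumerate}
Condition on all random choices made before this creation. The parent is then fixed. So are its scores and values for all $t\le n$, since Definition~\ref{def:model} does not refer to the time at which a model is discarded. By Lemma~\ref{lem:sample}, Lemma~\ref{lem:tools}(b), Theorem~\ref{thm:child} and \eqref{eq:sizes}, the conditional probability of failure is at most $(2n+4)e^{-\tau}$. There are at most $L(n+1)$ pairs $(j,\sigma)$, and $(2n+4)(n+1)\le12n^2$. Thus, with probability at least $1-\delta$, no creation fails. We assume this from now on.

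\medskip\noindent\emph{Proof of \eqref{eq:A}.} We show by induction on $t$ that \eqref{eq:child} holds at time $t$ for every active parent and child. Suppose that this is true in all earlier rounds. By \eqref{eq:childscore}, in each round $i<t$ the score of every active model is at most the score $\hat h_i$ of the leaf.

Take the model at level $j\ge1$ that is active in round $t$. Let it have started at $\sigma$, and its parent at $s\le\sigma$. The parent was active in rounds $s+1,\dots,t$, so its scores satisfy
\[
g_i/(1+g_i)\le\hat\ell_i\le\mu_i\qquad(s<i<t).
\]
As (F1) did not occur, the summary at time $\sigma$ was accurate. The load of the child at the end of round $t-1$ was at most $b_j$, so \eqref{eq:budget} holds with $b=b_j$. As (F3) did not occur, \eqref{eq:child} holds at time $t$. This completes the induction.

Chaining \eqref{eq:childscore} gives $h_t\le\hat h_t\le(1+8\eta)^Lh_t\le(1+\varepsilon)h_t$. It also follows that the hypothesis of Lemma~\ref{lem:sample}, and hence its conclusion, holds for every summary computed.

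\medskip\noindent\emph{Proof of \eqref{eq:B}.} We claim that a model at level $j$, started at $s$ and active in round $t$, satisfies
\begin{equation}\label{eq:telescope}
(1-9\eta)^{k-j}V_t\le\sum_{s<i\le t}q_i\le(1+\eta/n)^{k-j}V_t .
\end{equation}
For the leaf, this is the first identity in \eqref{eq:rls}. For $j<k$, the periods of activity of its children divide $(s,t]$ into at most $n$ nonempty intervals. Apply \eqref{eq:childvalue} at the right end of each interval and add. The increments of $V$ telescope, $V$ is nondecreasing with $V_s=0$, and $2n\zeta=\eta/n$. The values of the children at these ends therefore sum to a number between $(1-9\eta)V_t$ and $(1+\eta/n)V_t$. Downward induction on $j$ proves \eqref{eq:telescope}.

At the root, $(1+\eta/n)^L\le1+\varepsilon/n$ gives \eqref{eq:B}. We also record that both factors in \eqref{eq:telescope} lie in $[1/2,2]$. In particular,
\begin{equation}\label{eq:Q}
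\OPT_t/2\le Q_t\le2\,\OPT_t .
\end{equation}

\medskip\noindent\emph{Proof of \eqref{eq:C}.} Consider the models held after Step~4 of round $t$, and mark their levels by superscripts. For $j\ge1$, we claim that
\begin{equation}\label{eq:small}
V_t^{(j)}\le4\eta^2R^{-j}\,\OPT_t .
\end{equation}
A model started at time $t$ has value zero. Any other model, started at $s<t$, was active in round $t$ and has load at most $b_j$. Hence
\[
\sum_{s<i\le t}q_i\le Q_t\sum_{s<i\le t}\frac{q_i}{Q_i}\le\frac{Q_tb_j}{d}\le\frac{\eta^2Q_t}{R^j},
\]
and \eqref{eq:small} follows from \eqref{eq:telescope} and \eqref{eq:Q}.

We now express $\hat\bw_t$ in the coordinates of each level. Put $\bal_k=\bm0$ and, for $j<k$,
\[
\bal_j=\tilde\ba+\sqrt{1+5\eta}\,\bB\bG\bal_{j+1},
\]
where $\tilde\ba$, $\bB$ and $\bG$ were used to create the current model at level $j+1$. Then $\hat\bw_t=\bc^{(j)}+\bZ^{(j)}\bal_j$ for every $j$. Let $P_j=F_t^{(j)}(\bal_j)$, so that $P_0=\mathcal L_t(\hat\bw_t)$.

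For the leaf, $P_k$ is the sum of its squared responses $r_i^2$. The formula for $\mathcal V$ gives $P_k\le\|\bH_t^{(k)}\|\,V_t^{(k)}$. Since $\bH_t^{(k)}\succeq\bI$ and the load of the leaf is at most $1/2$, \eqref{eq:rls} gives
\[
\|\bH_t^{(k)}\|\le\det\bH_t^{(k)}=\prod_i(1-\hat\ell_i)^{-1}\le\Bigl(1-\sum_i\hat\ell_i\Bigr)^{-1}\le2,
\]
where $i$ ranges over the rows seen by the leaf. Thus $P_k\le2V_t^{(k)}$.

For $j<k$, let $\sigma$ be the starting time of level $j+1$. With $\bT$ as in the proof of Theorem~\ref{thm:child}, and with $V_\sigma$, $\ba_\sigma$ and $\bH_\sigma$ referring to level $j$,
\[
P_j=V_\sigma+\bigl\|\bH_\sigma^{1/2}(\tilde\ba-\ba_\sigma)+\bT\bG\bal_{j+1}\bigr\|^2+\sum_{\sigma<i\le t}(y_i-\bx_i^\top\hat\bw_t)^2 .
\]
The summary is accurate and (F2) did not occur. The middle term is therefore at most
\[
(1+\eta^{-1})\zeta^2V_\sigma+(1+\eta)(1+7\eta)(\sqrt R+2)^2\|\bal_{j+1}\|^2\le\eta V_\sigma+\theta\|\bal_{j+1}\|^2,
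\]
where $\theta=(1+9\eta)(\sqrt R+2)^2\ge1$. Consequently,
\[
P_j\le(1+\eta)V_t^{(j)}+\theta P_{j+1}.
\]
Since $\sqrt R=8L$, we have $\theta^j\le R^je^{9\eta L+1/2}\le2R^j$ for $j\le L$. Unrolling the recursion and using \eqref{eq:small},
\[
P_0\le(1+\eta)\OPT_t+\sum_{j=1}^k4R^jV_t^{(j)}\le(1+\eta+16L\eta^2)\OPT_t\le(1+\varepsilon)\OPT_t .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:time}}

\begin{proof}
We work on the good event of the previous proof.

\medskip\noindent\emph{Number of models.} Let $M=\sum_{t\le n}\mu_t$. By \eqref{eq:A} and \eqref{eq:sumlev}, $\sum_t\hat\ell_t\le2d\log\kappa$. If $\by=\bm0$, all $q_t$ vanish. Otherwise, \eqref{eq:rls} and \eqref{eq:Q} give $Q_t=0$ for $t<t_0$, $Q_{t_0}\ge y_{t_0}^2/(2+2h_{t_0})$, and $Q_n\le2\|\by\|^2$. Hence
\[
\sum_tq_t/Q_t\le1+\log(Q_n/Q_{t_0})\le1+\log4\kappa,
\]
and $M=\Oh(d\log2\kappa)$.

The definitions \eqref{eq:levels} imply
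\begin{equation}\label{eq:ratios}
m_j=\Ot(b_{j+1}/\varepsilon^2)\quad(0\le j<k),\qquad b_j/b_{j+1}=\Ot(1)\quad(1\le j<k).
\end{equation}
For $j=k-1$, these follow from the maximality of $k$, which gives $d/R^{k-1}<C_1R^2\tau/\eta^2$. In particular, $m_k\le m_{k-1}=\Ot(\varepsilon^{-2})$.

Let $N_j$ be the number of models created at level $j$. Level $i$ exceeds its budget at most $M/b_i$ times, and $b_i\ge2b_{i+1}$. Therefore $N_j\le1+\sum_{i\le j}M/b_i\le1+2M/b_j$, and
\begin{equation}\label{eq:count}
N_{j+1}=\Ot\Bigl(1+\frac{M}{\varepsilon^2m_j}\Bigr)\qquad(0\le j<k).
\end{equation}
So the root has $\Ot(\varepsilon^{-2})$ children. A model at level $1\le j<k$ has load at most $b_j$ whenever it is summarized, and its load grows by more than $b_{j+1}$ between consecutive summaries. It thus has at most $1+b_j/b_{j+1}=\Ot(1)$ children.

\medskip\noindent\emph{Dense operations.} Consider the creation of a child of a model at level $j$. By Lemma~\ref{lem:sample}, $|S|=\Ot(m_j)$ if $j\ge1$, and $|S|=\Ot(d/\varepsilon^2)$ if $j=0$. Multiplying in square blocks of size $m_j$, we form the sampled features, $\tilde\bH$, $\bB$ and $\bZ\bB\bG$ in time
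\[
\Oh\bigl((1+|S|/m_j)\,d\,m_j^{\omega-1}\bigr).
\]
The products with $\bZ$, $\bZ^\top$ and $\tilde\bH^{-1}$ in \eqref{eq:iterate} add $\Ot(dm_j)$. By \eqref{eq:count}, the total for each level $j\ge1$ is $\Ot(d^2m_j^{\omega-2}/\varepsilon^2)=\Ot(d^\omega/\varepsilon^2)$. The total for the root is $\Ot(d^\omega/\varepsilon^4)$.

\medskip\noindent\emph{Passes over stored rows.} A summary makes $\Ot(1)$ passes over the rows seen by its model, at a cost of $\Oh(1+\nnz(\bx_i))$ for row $i$ in each pass. Each row is seen by one model per level, and each model is summarized $\Ot(\varepsilon^{-2})$ times. The total is $\Ot((n+\nnz(\bX))/\varepsilon^2)$.

\medskip\noindent\emph{The leaf.} Steps 1--3 take $\Oh(m_k\nnz(\bx_t)+m_k^2+k)$ time in round $t$. The total is $\Ot(\nnz(\bX)/\varepsilon^2+n/\varepsilon^4)$. Adding the three contributions proves the theorem.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:regret} and \ref{cor:ar}}

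\begin{proof}[Proof of Corollary~\ref{cor:regret}]
We have $y_i-\tilde y_i=(1-\hat\ell_i)(y_i-\hat y_i)+\hat\ell_iy_i$. By convexity,
\[
(y_i-\tilde y_i)^2\le q_i+\hat\ell_iy_i^2\le q_i+(1+\varepsilon)Y^2\ell_i .
\]
Sum over $i\le t$, and apply \eqref{eq:B}, \eqref{eq:sumlev} and $\OPT_t\le\mathcal L_t(\bm0)\le nY^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ar}]
The covariates are handled as sparse vectors, as before, and the weights are scalar factors. The algorithm uses the lagged part of the rows in three ways.

First, it writes out sampled rows. This takes $\Oh(d)$ time each, and is covered by the dense operations.

Second, \eqref{eq:iterate} multiplies a block of $l$ consecutive rows, or its transpose, by a vector. Without the weights, the lagged part of this block is a Toeplitz matrix. The fast Fourier transform (FFT) computes the product in $\Ot(l+p)$ time. The term $l$ contributes $\Ot(n/\varepsilon^2)$ in total, and the term $p$ is covered by the dense operations.

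Third, a leaf needs the inner products of each new row with $m_k+1$ fixed vectors, namely $\bc$ and the columns of $\bZ$. For each vector we use convolution without delay \cite{Gardner}. Divide the lags into groups $[2^r,2^{r+1})$ with $2^r\le p$. For $t<t'\le t+2^r$, the contribution of group $r$ to round $t'$ involves only values $\chi_i$ with $i\le t$. These $2^r$ contributions can therefore be computed at time $t$ by an FFT of length $\Oh(2^r)$. We do this when the leaf starts and every $2^r$ rounds afterwards. A leaf active for $l$ rounds then costs $\Ot(m_k(l+p))$. There are $N_k\le1+4M=\Ot(d)$ leaves, so the total is $\Ot((n+dp)/\varepsilon^2)$.

All other costs are as in the proof of Theorem~\ref{thm:time}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:adaptive}}

\begin{proof}
We use a union bound over message sequences, as in \cite{BJWY}. Fix any internal randomness of the source of the data. Let $\tau_0=\tau-\beta$ be the original parameter in \eqref{eq:params}. Exact summaries are accurate, so (F1) is not needed, and the probability bound for (F2) does not involve the data.

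For (F3), consider a child at level $j$ and time $\sigma$, and condition on the history before its matrix $\bG$ is drawn. Since $\mu_i\ge\beta$, the child can be active in round $t$ only if $\beta(t-\sigma-1)\le b_j$. We restrict (F3) to such $t$. The rows and responses of rounds $\sigma+1,\dots,t$ are determined by the $t-\sigma$ messages of those rounds. They therefore belong to a list of at most
\[
2^{\beta(t-\sigma)}\le e^{b_j+\beta}
\]
sequences, and this list does not depend on $\bG$. By \eqref{eq:sizes}, Theorem~\ref{thm:child} applies with $\tau+b_j$ in place of $\tau$ to each sequence in the list that satisfies \eqref{eq:budget} with $b=b_j$. The probability of failure at time $t$ is thus at most $2e^{b_j+\beta}e^{-\tau-b_j}=2e^{-\tau_0}$. As before, the total probability of failure is at most $\delta$. The rest of the proof of Theorem~\ref{thm:accuracy} is deterministic. It uses \eqref{eq:child} only for active children, and uses the loads only through $\mu_i\ge\hat\ell_i+dq_i/Q_i$, so it applies unchanged.

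For the running time, we now have $M=\Oh(n\beta+d\log2\kappa)$, and \eqref{eq:ratios} and \eqref{eq:count} still hold. A model at level $1\le j<k$ has seen at most $b_j\le m_j$ rows when it is summarized. Its exact summary and its child therefore cost $\Oh(dm_j^{\omega-1})$. For the root, we keep $\bH_\sigma$ and $\sum_{i\le\sigma}r_i\bz_i$, and at each summary we add the new rows in blocks of at most $d$. Together with the factorizations and the children, this costs $\Oh(nd^{\omega-1}+N_1d^\omega)$. By \eqref{eq:count}, the total for all levels is $\Ot((n+d)d^{\omega-1}/\varepsilon^2)$. Steps 1--3 add $\Ot(nd/\varepsilon^2+n/\varepsilon^4)$, which completes the proof.
\end{proof}

\end{document}
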